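# The David–Semmes theorem and its converse in graded groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hoffman and Jaye proved that an Ahlfors regular measure in parabolic space or a Heisenberg group is uniformly rectifiable if all horizontally odd singular integrals are bounded on it and a packing condition, HSDC, holds. We extend this theorem to graded groups of arbitrary step, prove a form of it that does not assume HSDC, and prove its converse in every codimension. In particular, in codimension one in any Carnot group, uniform rectifiability is equivalent to the boundedness of all odd singular integrals. It follows that the Riesz transform is bounded on every intrinsic Lipschitz graph of codimension one in $\mathbb H^N$, $N\ge2$. We also answer a question of Chousionis, Li and Young in $\mathbb H^1$.

## 1. Introduction

### 1.1. Setting

Let $\mathfrak g=V_1\oplus V_2\oplus\cdots$ be a finite-dimensional Lie algebra with $[V_i,V_j]\subset V_{i+j}$ and $n=\dim V_1\ge1$. The *graded group* $\mathbb G$ is $\mathfrak g$ with the Baker–Campbell–Hausdorff product, so $p^{-1}=-p$. We do not assume that $V_1$ generates $\mathfrak g$; if it does, $\mathbb G$ is a Carnot group. The groups $\mathbb G_\eta$ of [HJ], which include parabolic space and $\mathbb H^N$, are the case $\mathfrak g=V_1\oplus V_2$ with $\dim V_2=1$.

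Let $\pi:\mathbb G\to V_1$ be the projection, which is a homomorphism. For real $r\neq0$, let $\delta_r$ be the automorphism acting on $V_i$ by $r^i$. Write $\bar p=\delta_{-1}p$. A function $\varphi$ is *odd* if $\varphi(\bar p)=-\varphi(p)$, and *even* if $\varphi(\bar p)=\varphi(p)$.

Fix an inner product making the layers orthogonal, and a distance $d(p,q)=\|q^{-1}p\|$ such that

- $\|\delta_rp\|=|r|\|p\|$, and $\|tp\|\le\|p\|$ for $|t|\le 1$;
- $|\pi p|\le\|p\|$, with equality on $V_1$.

Such a choice exists by [HS], and the Korányi distance used in [HJ] is one. Balls $B(p,r)$ are open. Let $X_1,X_2,\dots$ be the left-invariant fields of an orthonormal basis adapted to the layers, with $X_i\in V_{w_i}$ and $X_1,\dots,X_n$ spanning $V_1$. For a word $I=(i_1,\dots,i_m)$ put $X^I=X_{i_1}\cdots X_{i_m}$ and $|I|=w_{i_1}+\dots+w_{i_m}$. A graded subalgebra $\mathfrak s$ has homogeneous dimension $\dim_h\mathfrak s=\sum_i i\dim(\mathfrak s\cap V_i)$, which is also its Hausdorff dimension.

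A *vertical $m$-plane* is a set $\pi^{-1}(x_0+W)$, where $W\subset V_1$ is an $m$-dimensional subspace. Fix $0\le k\le n-1$ and let
$$s=\dim_h\mathfrak g-(n-k)$$
be the dimension of vertical $k$-planes. We assume $s>0$. In $\mathbb G_\eta$ we have $s=k+2$.

Throughout, $\mu$ is an *$s$-regular* measure with support $E$ and $D=\operatorname{diam}E\in(0,\infty]$. This means that
$$C_0^{-1}r^s\le\mu(B(p,r))\le C_0r^s\qquad(p\in E,\ 0<r<D).$$
A function $a\geq 0$ on $E\times(0,\infty)$ is *Carleson* if
$$\int_0^R\int_{B(z,R)}a(p,r)\,d\mu(p)\frac{dr}r\le CR^s\qquad(z\in E,\ R>0).$$
A set is Carleson if its indicator is. Put
$$\beta_m(p,r)^2=\inf_P\ r^{-s-2}\int_{B(p,r)}\operatorname{dist}(q,P)^2\,d\mu(q),\qquad\beta=\beta_k,$$
where $P$ ranges over vertical $m$-planes. As in [HJ], $\mu$ is *uniformly rectifiable* if $\beta^2$ is Carleson.

A kernel $K\in C^\infty(\mathbb G\setminus\{0\})$ is *admissible* if it is odd and $|X^IK(p)|\le C_I\|p\|^{-s-|I|}$ for all $I$. It is *bounded on $L^2(\mu)$* if the operators
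$$T_{K,\epsilon}f(p)=\int_{d(p,q)>\epsilon}K(q^{-1}p)f(q)\,d\mu(q)$$
are bounded on $L^2(\mu)$ uniformly in $\epsilon$. By Cotlar's inequality, this is equivalent to the bound on maximal truncations used in [HJ].

Call a measure $\omega$ *exotic* if it is $s$-regular with constant $C_0$, $0\in\operatorname{supp}\omega$, and there is a subspace $S\subset V_1$ with $\dim S>k$ such that $\operatorname{supp}\omega\subset\pi^{-1}(S)$ and $\omega$ is invariant under left translation by every element of $S$. Let $\mu_{p,r}$ be $r^{-s}$ times the image of $\mu$ under $q\mapsto\delta_{1/r}(p^{-1}q)$. Let $\mathcal X_\varepsilon$ be the set of $(p,r)\in E\times(0,\infty)$ for which some exotic $\omega$ satisfies
$$\sup\Big\{\Big|\int h\,d(\mu_{p,r}-\omega)\Big|:\ \operatorname{Lip}h\le1,\ \operatorname{supp}h\subset B(0,3)\Big\}<\varepsilon .$$
In $\mathbb G_\eta$, the condition $\varepsilon$-HSDC of [HJ] implies that $\mathcal X_\varepsilon$ is Carleson; see Section 6.

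### 1.2. Previous results

In $\mathbb R^n$, David and Semmes [DS] proved that $\mu$ is uniformly rectifiable if and only if all admissible kernels are bounded. In $\mathbb H^1$, Orponen [Or] showed that boundedness implies the weak geometric lemma. Hoffman and Jaye [HJ] proved that in $\mathbb G_\eta$, boundedness together with HSDC implies uniform rectifiability. They also showed that HSDC is necessary, that it cannot in general be omitted, and that it is vacuous in $\mathbb H^N$ when $k\ge N$.

In parabolic space, the converse is known in codimension one by work of Bortz, Hoffman, Hofmann, Luna García and Nyström [BHHLN]. Hoffman [Ho] treats regular $\operatorname{Lip}(1,1/2)$ graphs of any codimension. He also proves an estimate in terms of $\alpha$-numbers for kernels that are even in time.

In non-abelian groups, boundedness on sets modelled on vertical planes was, to our knowledge, known only for special classes of graphs. These include intrinsic $C^{1,\alpha}$ graphs in $\mathbb H^1$ [CFO] and in step two [CLZ], and graphs in $\mathbb H^1$ satisfying a Dini condition on their vertical oscillation [FO]. Chousionis, Li and Young proved that $\beta^2$ is Carleson on intrinsic Lipschitz graphs in $\mathbb H^N$, $N\ge2$ [CLY1]. In $\mathbb H^1$ they constructed an intrinsic Lipschitz graph on which the Riesz transform is unbounded, and they asked whether the Carleson condition on the $\beta$-numbers restores boundedness [CLY2, Section 1].

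In a different direction, [Ho] and [HHM] deduce parabolic uniform rectifiability from the Riesz transform alone, under geometric hypotheses stronger than HSDC. We do not address that single-kernel problem.

### 1.3. New results

The three theorems hold in every graded group and for every $k$ as above.

**Theorem 1 (no HSDC hypothesis).** *If every admissible kernel is bounded on $L^2(\mu)$, then $\beta^2(1-\mathbf 1_{\mathcal X_\varepsilon})$ is Carleson for every $\varepsilon>0$.*

This contains the main theorem of [HJ]. It is new even in parabolic space, since it applies when HSDC fails. For small $\varepsilon$ we have $\beta\gtrsim1$ on $\mathcal X_\varepsilon$, so it identifies exactly the balls responsible for a failure of uniform rectifiability.

**Theorem 2 (converse).** *If $\mu$ is uniformly rectifiable, then every admissible kernel is bounded on $L^2(\mu)$.*

**Theorem 3 (characterization).** *The measure $\mu$ is uniformly rectifiable if and only if every admissible kernel is bounded on $L^2(\mu)$ and $\mathcal X_\varepsilon$ is Carleson for some $\varepsilon>0$.*

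*Suppose that every $(k+1)$-dimensional subspace of $V_1$ generates a subalgebra of homogeneous dimension greater than $s$. Then uniform rectifiability is equivalent to boundedness alone. This is the case in every Carnot group when $k=n-1$, and in $\mathbb H^N$ when $N\le k\le 2N-1$.*

**Corollary 4.** *Let $\Gamma\subset\mathbb H^N$ be an intrinsic Lipschitz graph over a vertical hyperplane, and let $\mu=\mathcal H^{2N+1}|_\Gamma$.*

1. *If $N\ge2$, all admissible kernels, including the Heisenberg Riesz kernel, are bounded on $L^2(\mu)$.*
2. *If $N=1$, all admissible kernels are bounded if and only if the squares of the $\beta$-numbers, in either their $L^1$ or their $L^2$ form, are Carleson. In particular, the question of [CLY2] has a positive answer.*

### 1.4. Method

For Theorem 1, a short excess-decay estimate of Campanato type (Lemma 3.2) replaces the cylinder blow-up of [JNT, HJ]. The kernel in that estimate is the one used for pruning in [HJ]. The use of random signs and reflections follows [DS, Or, HJ].

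For Theorem 2 we use neither parametrizations nor corona decompositions. We first control the analogues of Tolsa's $\alpha$-numbers [To] by constructing an approximate martingale of densities. This rests on the principle, familiar from Reifenberg-type theorems [DT], that area changes only to second order in $\beta$. We then verify the hypotheses of the $T(1)$ theorem by a quasiorthogonality argument in the spirit of [To]. Admissible kernels need not satisfy $K(p^{-1})=-K(p)$, and their symmetric part requires a separate argument.

## 2. Preliminaries

Implicit constants depend on $\mathbb G$, $k$ and $C_0$, and on the Carleson constants and kernel bounds being assumed.

The bound $\mu(B(p,r))\lesssim r^s$ holds for all $p\in\mathbb G$ and $r>0$, so $\beta_m\lesssim1$. If $a$ is Carleson and $A>0$, then so is $a(p,Ar)$, with no larger constant when $A\le1$. By Fubini's theorem, so is $r^{-s}\int_{B(p,Ar)}a(q,r)\,d\mu(q)$.

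If $D<\infty$, then $E\times[cD,\infty)$ is Carleson for each $c>0$. So for bounded $a$ it suffices to check the Carleson condition for $R<cD$. We also have $\beta(p,r)\lesssim\beta(p',r')$ when $B(p,r)\subset B(p',r')$ and $r'\lesssim r$. This lets us pass between Carleson integrals and sums over nets at geometric scales.

We say that a smooth function $h$ has *size $t$ at scale $r$* (on a set $U$) if $r^{|I|}|X^Ih|\lesssim_I t$ (on $U$) for every word $I$. This notion is invariant under left translations and compatible with dilations. On a bounded set, size $t$ at scale $1$ means that every Euclidean derivative is $O(t)$. Thus local estimates reduce, by translation and dilation, to ordinary calculus. A function of size $t$ at scale $r$ has $\operatorname{Lip}h\lesssim t/r$.

We write $\mu*\varphi(p)=\int\varphi(q^{-1}p)\,d\mu(q)$, so that $X_i(\mu*\varphi)=\mu*X_i\varphi$.

For $P=\pi^{-1}(x_0+W)$, let $\nu_P(q)$ be the orthogonal projection of $\pi q-x_0$ onto $W^\perp\subset V_1$. Then $q\cdot\nu_P(q)^{-1}\in P$ and $\operatorname{dist}(q,P)=|\nu_P(q)|$.

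Let $\lambda_P$ be Euclidean surface measure on $P$. Left and right translations map fibres of $\pi$ onto fibres and preserve their Lebesgue measures. Hence they carry $\lambda_P$ to $\lambda_{gP}$ and $\lambda_{Pg}$. For a vertical $k$-plane, $\lambda_P(B(p,r))\approx r^s$ when $p\in P$. Moreover,
$$\int h(qu)\,d\lambda_P(q)=\int h\,d\lambda_P\quad(u\in\pi^{-1}(W)),\qquad \int X_ih\,d\lambda_P=0\quad(i>n) \tag{2.1}$$
for $h\in C_c^\infty(\mathbb G)$. The fields $X_i$ with $i>n$ annihilate functions of $\pi q$.

Two vertical $k$-planes are *$\epsilon$-close at $(z,r)$* if $|\nu_P(q)-\nu_{P'}(q)|\le\epsilon(r+d(q,z))$ for all $q$. The orthogonal projections onto their directions then differ by at most $\epsilon$.

**Lemma 2.1.** *Let $p\in E$ and $r<D$. If vertical $k$-planes $P,P'$ satisfy $\int_{B(p,r)}(|\nu_P|+|\nu_{P'}|)\,d\mu\le\epsilon r^{s+1}$, then they are $C\epsilon$-close at $(p,r)$.*

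*Proof.* This is the usual argument from [DS]. Take $p=0$ and $r=1$. By Chebyshev's inequality, the set $F\subset B(0,1)$ where $|\nu_P|+|\nu_{P'}|\le2C_0\epsilon$ has $\mu(F)\ge1/(2C_0)$.

If $m<k$, the part of $B(0,1)$ within distance $t<1$ of a vertical $m$-plane is covered by $O(t^{1-s})$ balls of radius $2t$. It therefore has measure $O(t)$. So we can choose $q_0,\dots,q_k\in F$ with each $\pi q_i$ at distance $\gtrsim1$ from the affine span of its predecessors.

Let $L$ be the $k$-plane spanned by the $\pi q_i$. On $L$, the affine maps $\nu_P$ and $\nu_{P'}$ are $O(\epsilon)$ at $\pi q_0$ and have slope $O(\epsilon)$. All three planes have the same dimension, so $P$ and $P'$ are both $C\epsilon$-close to $\pi^{-1}(L)$. ∎

For $v\in V_1$, let $X_v$ be the corresponding left-invariant field.

**Lemma 2.2.** *Let $P=\pi^{-1}(x_0+W)$ and $P'$ be $\epsilon$-close at $(z,r)$, and let $h$ be supported in $B(z,Cr)$.*

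*(a) We have $|\int h\,d(\lambda_P-\lambda_{P'})|\lesssim\epsilon r^{s+1}\operatorname{Lip}h$.*

*(b) Suppose $h$ has size $1$ at scale $r$, and $|X_vh|\lesssim\epsilon/r$ on $P$ for all unit $v\in W^\perp$. Then $|\int h\,d(\lambda_P-\lambda_{P'})|\lesssim\epsilon^2r^s$.*

*Proof.* Note that $|h|\lesssim r\operatorname{Lip}h$. Both claims are trivial unless $\epsilon$ is small. In that case $\pi P'$ is the graph of an affine map $u:\pi P\to W^\perp$ with $|Du|\lesssim\epsilon$ and $|u(\pi q)|\lesssim\epsilon(r+d(q,z))$. The map $q\mapsto q\cdot u(\pi q)$ takes $P$ onto $P'$ and is a right translation on each fibre. Hence
$$\int h\,d\lambda_{P'}=\sqrt{\det(I+Du^TDu)}\int h\big(q\cdot u(\pi q)\big)\,d\lambda_P(q).$$
The square root is $1+O(\epsilon^2)$, and $d(qu,q)=|u|$. This gives (a). For (b), use $h(qu)=h(q)+X_uh(q)+O(|u|^2/r^2)$. ∎

**Lemma 2.3.** *Let $\tilde\beta(p,r)=\inf_Pr^{-s-1}\int_{B(p,r)}|\nu_P|\,d\mu$, where $P$ ranges over vertical $k$-planes. Then $\tilde\beta^2$ is Carleson if and only if $\beta^2$ is.*

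*Proof.* Clearly $\tilde\beta\lesssim\beta$. Conversely, let $2r<D$, let $P$ be optimal for $\tilde\beta(p,2r)$, and let $q\in E\cap B(p,r)$. The optimal planes for $\tilde\beta(q,2^{-l}r)$ approach $q$ as $l\to\infty$. Comparing $P$ with the first of them, and each with the next, by Lemma 2.1 gives
$$|\nu_P(q)|\lesssim r\tilde\beta(p,2r)+\sum_{l\ge0}2^{-l}r\,\tilde\beta(q,2^{-l}r).$$
Therefore
$$\beta(p,r)^2\lesssim\tilde\beta(p,2r)^2+\sum_{l\ge0}2^{-l}r^{-s}\int_{B(p,r)}\tilde\beta(q,2^{-l}r)^2\,d\mu(q).$$
The right side is Carleson if $\tilde\beta^2$ is. ∎

## 3. Proof of Theorem 1

Assume that every admissible kernel is bounded. Put $\varphi_r=r^{-s}\varphi\circ\delta_{1/r}$.

**Lemma 3.1.** *For every odd $\varphi\in C_c^\infty(\mathbb G)$, the function $|\mu*\varphi_r(p)|^2$ is Carleson.*

*Proof.* The admissible kernels form a Fréchet space. Consider the functionals $K\mapsto\langle T_{K,\epsilon}f,g\rangle$, where $f,g$ are bounded, compactly supported and normalized in $L^2(\mu)$. They are continuous and pointwise bounded. By the Banach–Steinhaus theorem, they are uniformly bounded on bounded sets.

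Since $s>0$, the finite sums $\sum_j\pm\varphi_{2^{-j}t}$ with $t>0$ form a bounded set. Letting $\epsilon\to0$ and averaging over signs gives
$$\sum_j\|(f\mu)*\varphi_{2^{-j}t}\|_{L^2(\mu)}^2\lesssim_\varphi\|f\|_{L^2(\mu)}^2 .$$
Take $f=\mathbf 1_{B(z,CR)}$, with $C$ depending on $\operatorname{supp}\varphi$, and integrate over $t\in[1,2]$. ∎

Fix an even $\psi\in C_c^\infty(B(0,1/2))$ with $\psi\ge0$ and $\psi=1$ on $B(0,1/4)$. The $V_1$-valued function $\Phi(q)=\psi(q)\,\pi q$ is odd. Put
$$\theta(p,r)^2=r^{-s}\int_{B(p,r)}|\mu*\Phi_r|^2\,d\mu .$$
By Lemma 3.1, $\theta^2$ is Carleson. The next lemma holds for every $s$-regular measure.

**Lemma 3.2 (excess decay).** *There are $\tau\in(0,1/8)$, $\epsilon_0>0$ and $C_1$, depending only on $\mathbb G,k,C_0$, such that for $0\le m\le n$, $p\in E$ and $r<D$,*
$$\beta_m(p,r)\le\epsilon_0\quad\Longrightarrow\quad\beta_m(p,\tau r)\le\tfrac12\beta_m(p,r)+C_1\theta(p,r).$$

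*Proof.* Take $p=0$ and $r=1$, and put $b=\beta_m(0,1)$. Let $P$ be an optimal plane, with direction $W$. Write $\nu=\nu_P$, and let $\Pi$ be the projection onto $W^\perp$.

On $B(0,1/8)$ we have $\mu*\psi\gtrsim1$, and $\mu*\psi$ has size $1$ at scale $1$. Since $\int_{B(0,1)}|\nu|\,d\mu\lesssim b$, the $W^\perp$-valued function
$$G=\frac{(\nu\mu)*\psi}{\mu*\psi}$$
has size $b$ at scale $1$ on $B(0,1/8)$. From $\nu(q)-\nu(q')=\Pi\pi(q'^{-1}q)$ we obtain
$$\nu-G=\frac{\Pi(\mu*\Phi)}{\mu*\psi}. \tag{3.1}$$

On $B(0,1/8)$ we have $|q|\lesssim\|q\|$ and $|q-\pi q|\lesssim\|q\|^2$. So Taylor's formula gives
$$G(q)=G(0)+L\pi q+O(b\|q\|^2),$$
where $L:V_1\to W^\perp$ is linear and $\|L\|\lesssim b$. Choose $\epsilon_0$ so that $\|L\|\le1/2$.

The map $\mathcal A(q)=\nu(q)-G(0)-L\pi q$ is affine in $\pi q$. Its linear part restricts on $W^\perp$ to $I-L$, whose inverse has norm at most $2$. Thus $P'=\{\mathcal A=0\}$ is a vertical $m$-plane, and $\operatorname{dist}(q,P')\le2|\mathcal A(q)|$. By (3.1),
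$$\operatorname{dist}(q,P')\lesssim|\mu*\Phi(q)|+b\tau^2\qquad(q\in B(0,\tau)).$$
Hence $\beta_m(0,\tau)\le C\tau b+C\tau^{-1-s/2}\theta(0,1)$, with $C$ independent of $\tau$. Choose $\tau$ with $C\tau\le1/2$. ∎

Let $\mathcal C_m$ be the set of $(p,r)$ for which exactly one of $\beta_m(p,r)$ and $\beta_m(p,\tau r)$ is at most $\epsilon_0$.

**Lemma 3.3.** *For each $m$, the function $\beta_m^2\mathbf 1_{\{\beta_m\le\epsilon_0\}}$ and the set $\mathcal C_m$ are Carleson.*

*Proof.* Fix $p\in E$ and $t<D$. For $j\ge0$ put $b_j=\beta_m(p,\tau^jt)$ and $\theta_j=\theta(p,\tau^jt)$. Split $\{j:b_j\le\epsilon_0\}$ into maximal intervals.

If such an interval has a last index $j$, then Lemma 3.2 forces $C_1\theta_j\ge\epsilon_0/2$. So the number of intervals is $\lesssim1+\sum_j\theta_j^2$. Within an interval $J$ we have $b_{j+1}^2\le\frac12b_j^2+2C_1^2\theta_j^2$, and hence $\sum_Jb_j^2\le2\epsilon_0^2+4C_1^2\sum_J\theta_j^2$. Therefore
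$$\sum_{j\ge0}\Big(b_j^2\mathbf 1_{\{b_j\le\epsilon_0\}}+\mathbf 1_{\mathcal C_m}(p,\tau^jt)\Big)\lesssim1+\sum_{j\ge0}\theta_j^2 .$$
For $R<D$, integrate against $d\mu(p)\,dt/t$ over $B(z,R)\times(\tau R,R)$. ∎

Choose odd functions $\varphi^1,\varphi^2,\ldots\in C_c^\infty(\mathbb G)$ such that every odd $\varphi\in C_c(\mathbb G)$ is a uniform limit of some of them, with supports in a fixed compact set. Call $(p,r)$ *$M$-good* if $r<\tau^MD$, if $(p,\tau^jr)\notin\mathcal C_m$ for all $m$ and all $|j|\le M$, and if
$$\sum_{i\le M}r^{-s}\int_{B(p,Mr)}|\mu*\varphi^i_r|^2\,d\mu<\frac1M .$$
By Lemmas 3.1 and 3.3 and Chebyshev's inequality, the pairs that are not $M$-good form a Carleson set. Also, $\beta$ is bounded and $\beta^2\mathbf 1_{\{\beta\le\epsilon_0\}}$ is Carleson. So Theorem 1 follows from the next lemma.

**Lemma 3.4.** *For every $\varepsilon>0$ there is $M$ such that each $M$-good pair with $\beta(p,r)>\epsilon_0$ belongs to $\mathcal X_\varepsilon$.*

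*Proof.* Suppose that for each $M$ there is a counterexample $(p_M,r_M)$, and put $\mu_M=\mu_{p_M,r_M}$. Along a subsequence, $\mu_M$ converges weakly to a measure $\omega$. This measure is $s$-regular at all scales with constant $C_0$, and $0\in\operatorname{supp}\omega$. By the Arzelà–Ascoli theorem, the convergence is uniform over the test functions defining $\mathcal X_\varepsilon$. So we reach a contradiction by showing that $\omega$ is exotic.

*Symmetries.* We have $\mu_M*\varphi^i\to\omega*\varphi^i$ locally uniformly, so $\int|\omega*\varphi^i|^2d\omega=0$. By continuity and density, $\omega*\varphi=0$ on $\operatorname{supp}\omega$ for every odd $\varphi\in C_c(\mathbb G)$.

Inversion commutes with $q\mapsto\bar q$. Hence also $\int\varphi(p^{-1}q)\,d\omega(q)=0$ for every $p\in\operatorname{supp}\omega$ and every such $\varphi$. This says that $\omega$ is invariant under
$$q\mapsto p\,\overline{p^{-1}q}=p\bar p^{-1}\bar q .$$
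Let $H$ be the closed subgroup of those $g$ whose left translation preserves $\omega$. Composing the reflections at $p$ and at $0$ gives
$$p\bar p^{-1}\in H\qquad(p\in\operatorname{supp}\omega). \tag{3.2}$$

*Horizontal span.* The numbers $\beta_m$ decrease in $m$, and $\beta_n=0$. Passing to a further subsequence, we may assume that the least $m$ with $\beta_m(p_M,r_M)\le\epsilon_0$ is independent of $M$. Then $m>k$. Goodness gives
$$\beta_m(p_M,\tau^jr_M)\le\epsilon_0<\beta_{m-1}(p_M,\tau^jr_M)\qquad(|j|\le M).$$
By weak convergence, and compactness of the set of planes meeting a closed ball, the numbers $\beta^\omega$ of $\omega$ satisfy
$$\beta^\omega_m(0,\tau^j)\le\epsilon_0,\qquad\beta^\omega_{m-1}(0,2\tau^j)\gtrsim\epsilon_0\qquad(j\in\mathbb Z). \tag{3.3}$$
The coefficient $\theta$ of $\omega$ vanishes. So Lemma 3.2 gives $\beta_m^\omega(0,\tau^j)\le2^{-l}\beta^\omega_m(0,\tau^{j-l})\le2^{-l}\epsilon_0$ for every $l\geq0$. Thus $\beta^\omega_m(0,\tau^j)=0$ for all $j$, and $S=\operatorname{span}\pi(\operatorname{supp}\omega)$ has dimension at most $m$.

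*Invariance.* Let $S'$ be the intersection of $V_1$ with the Lie algebra of $H$. Since $H\subset\operatorname{supp}\omega$, we have $S'\subset S$.

Suppose that $\dim S'<m$. By (3.3), there are $q_j\in\operatorname{supp}\omega\cap B(0,2\tau^j)$ with $\operatorname{dist}(\pi q_j,S')\gtrsim\tau^j$. By (3.2), the points $g_j=q_j\bar q_j^{-1}$ lie in $H$. We have $\pi g_j=2\pi q_j$, and the higher components of $g_j$ are $O(\tau^{2j})$ as $j\to+\infty$. So a subsequence of the vectors $\tau^{-j}g_j$ converges to some $v\in V_1\setminus S'$.

Integer multiples in $\mathfrak g$ are powers in $\mathbb G$. Hence $tv=\lim\lfloor t\tau^{-j}\rfloor g_j\in H$ for every real $t$. This gives $v\in S'$, a contradiction. Therefore $S'=S$ has dimension $m>k$, and $\omega$ is exotic. ∎

## 4. Approximation by flat measures

In this section and the next, $\mu$ is uniformly rectifiable.

Let $C_2$ be the constant in (4.5) below. Define $\alpha(p,r)$ to be the least $\alpha\ge0$ for which there are a vertical $k$-plane $P$ and $\rho\in[0,C_2]$ such that
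$$\Big|\int h\,d(\mu-\rho\lambda_P)\Big|\le\alpha r^{s+1}\operatorname{Lip}h\quad\text{whenever }\operatorname{supp}h\subset B(p,r),$$
and
$$\int_{B(p,r)}|\nu_P|^2\,d\mu\le\alpha^2r^{s+2}.$$
The minimum exists by compactness. Taking $\rho=0$ and $P\ni p$ shows that $\alpha\lesssim1$. As for $\beta$, we have $\alpha(p,r)\lesssim\alpha(p',r')$ when $B(p,r)\subset B(p',r')$ and $r'\lesssim r$.

**Proposition 4.1.** *The function $\alpha^2$ is Carleson.*

*Proof.* Let $r_j=100^{-j}$, and consider only those $j$ with $r_j<D$.

**Step 1: planes and partitions of unity.** For $p\in E$, let $P_j(p)$ be optimal for $\beta(p,r_j)$. Its projection passes through the barycentre of $\pi_\#(\mu|_{B(p,r_j)})$, so $\operatorname{dist}(p,P_j(p))\le r_j$. Let $\{z_a\}_{a\in I_j}$ be a maximal $r_j$-separated subset of
$$E_j=\bigcup_{p\in E}P_j(p)\cap B(p,10^4r_j).$$
For $a\in I_j$, choose $p_a\in E$ with $z_a\in P_a:=P_j(p_a)$ and $d(z_a,p_a)<10^4r_j$. Write $W_a,\nu_a,\lambda_a$ for the objects attached to $P_a$, and put $\epsilon_a=\beta(p_a,10^5r_j)$. The balls $B(p_a,r_j)$, $a\in I_j$, have bounded overlap.

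Comparing with an optimal plane for $\epsilon_a$ by Lemma 2.1, we find that for every $p\in E\cap B(p_a,3\cdot10^4r_j)$,
$$P_j(p)\text{ and }P_{j+1}(p)\text{ are }C\epsilon_a\text{-close to }P_a\text{ at }(z_a,r_j). \tag{4.1}$$

Fix $\zeta\in C_c^\infty(B(0,7))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,6)$. Put
$$\phi_a(q)=\zeta\Big(\delta_{1/r_j}\big(z_a^{-1}\,q\,\nu_a(q)^{-1}\big)\Big)\,\zeta\big(\nu_a(q)/r_j\big).$$
This function has size $1$ at scale $r_j$, equals $1$ on $B(z_a,3r_j)$, and is supported in $B(z_a,14r_j)$. If $q\in P_a$ and $v\in W_a^\perp$ is small, then $\phi_a(qv)=\phi_a(q)$. So
$$X_v\phi_a=0\ \text{ on }P_a\qquad(v\in W_a^\perp). \tag{4.2}$$

Let $\Theta$ be smooth and positive, with $\Theta(t)\ge t$ for all $t$ and $\Theta(t)=t$ for $t\ge1$. Set $\chi_a=\phi_a/\Theta(\sum_{c\in I_j}\phi_c)$. Then $\chi_a$ has size $1$ at scale $r_j$, and $\chi_a\gtrsim1$ on $B(z_a,3r_j)$. We have $\sum_{a\in I_j}\chi_a\le1$. Equality holds at distance less than $2r_j$ from $E_j$, and hence at distance less than $r_j$ from $E$.

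Call $a\in I_j$ *active* if $\operatorname{dist}(z_a,E)\le15r_j$. If $b\in I_{j+1}$ is active, then $\operatorname{supp}\chi_b$ lies within $29r_{j+1}$ of $E$, so $\sum_{a\in I_j}\chi_a=1$ on it. If $a\in I_j$ is active, then
$$0\le1-\sum_{b\in I_{j+1}}\chi_b\lesssim\epsilon_a^2\qquad\text{on }P_a\cap\operatorname{supp}\chi_a. \tag{4.3}$$
This is trivial unless $\epsilon_a$ is small. In that case take $p\in E$ with $d(p,z_a)\le15r_j$. By (4.1), every point of $P_a\cap\operatorname{supp}\chi_a$ is within $r_{j+1}$ of $P_{j+1}(p)\cap B(p,30r_j)\subset E_{j+1}$. So the sum in (4.3) equals $1$.

**Step 2: area is almost monotone.** For $a\in I_j$ and $b\in I_{j+1}$ put
$$m_a=\int\chi_a\,d\lambda_a\approx r_j^s,\qquad m_{ab}=\int\chi_a\chi_b\,d\lambda_b .$$
Then $\sum_am_{ab}\le m_b$, with equality if $b$ is active. We claim that
$$\sum_bm_{ab}\le m_a+C\epsilon_a^2r_j^s. \tag{4.4}$$

Let $q\in P_a\cap B(z_a,14r_j)$, and let $v\in W_a^\perp$ be a unit vector. Let $c\in I_j\cup I_{j+1}$ with $q\in\operatorname{supp}\phi_c$. By (4.1), there are $q'\in P_c$ and $v'\in W_c^\perp$ with $d(q,q')\lesssim\epsilon_ar_j$ and $|v-v'|\lesssim\epsilon_a$. Then (4.2) gives $|X_v\phi_c(q)|\lesssim\epsilon_a/r_j$.

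By the chain rule, $|X_v(\chi_a\chi_b)|\lesssim\epsilon_a/r_j$ on $P_a$. Lemma 2.2(b) now gives
$$m_{ab}=\int\chi_a\chi_b\,d\lambda_a+O(\epsilon_a^2r_j^s).$$
Summing over the boundedly many $b$ with $\chi_a\chi_b\not\equiv0$ proves (4.4).

**Step 3: densities.** Fix a large $J$. Define functions on $E$ by $\xi_a=\chi_a$ for $a\in I_J$, and recursively by
$$\xi_a=\sum_{b\in I_{j+1}}\frac{m_{ab}}{m_b}\,\xi_b\qquad(a\in I_j,\ j<J).$$
If $m_{ab}\ne0$, then $d(z_a,z_b)\le14.14\,r_j$. By downward induction, $\xi_a$ vanishes off $B(z_a,15r_j)$. In particular $\xi_b\equiv0$ unless $b$ is active, and induction then gives $\sum_{a\in I_j}\xi_a=1$ on $E$.

The numbers $\rho_a^J=m_a^{-1}\int\xi_a\,d\mu$ are therefore bounded by a constant $C_2=C_2(\mathbb G,k,C_0)$. Let $J\to\infty$ along a diagonal subsequence. We obtain numbers $\rho_a$ with
$$0\le\rho_a\le C_2,\qquad\rho_a=0\text{ unless $a$ is active},\qquad m_a\rho_a=\sum_bm_{ab}\rho_b. \tag{4.5}$$

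Put $\mu_j=\sum_{a\in I_j}\rho_a\chi_a\lambda_a$. Let $h$ be Lipschitz with compact support. Both $\int h\,d\mu$ and $\sum_{a\in I_j}\rho^J_a\int h\chi_a\,d\lambda_a$ differ from $\sum_{a\in I_j}h(z_a)\int\xi_a\,d\mu$ by $O_h(r_j)$, uniformly in $J$. Hence $\int h\,d\mu_j\to\int h\,d\mu$ as $j\to\infty$.

**Step 4: the energy estimate.** For $a\in I_j$ define $\gamma_a\ge0$ by
$$\gamma_a^2r_j^s=\sum_bm_{ab}(\rho_b-\rho_a)^2 .$$
Expanding the square and using (4.4) and (4.5), we get
$$\gamma_a^2r_j^s\le\sum_bm_{ab}\rho_b^2-m_a\rho_a^2+C\epsilon_a^2r_j^s .$$

Fix $z\in E$ and $j_0$. For $j\ge j_0$ put
$$I_j'=\{a\in I_j:d(z_a,z)\le30r_{j_0}-20r_j\},\qquad\mathcal E_j=\sum_{a\in I_j'}m_a\rho_a^2 .$$
Regularity and bounded overlap give $\#I_j'\lesssim(r_{j_0}/r_j)^s$, so $0\le\mathcal E_j\lesssim r_{j_0}^s$. If $a\in I_j'$ and $m_{ab}\ne0$, then $b\in I_{j+1}'$. Since $\sum_am_{ab}\le m_b$, it follows that
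$$\sum_{a\in I_j'}\gamma_a^2r_j^s\le\mathcal E_{j+1}-\mathcal E_j+C\sum_{a\in I_j'}\epsilon_a^2r_j^s .$$
Put $e_a=\gamma_a+\epsilon_a$. Summing in $j$ and using that $\beta^2$ is Carleson, we obtain
$$\sum_{j\ge j_0}\sum_{a\in I_j'}e_a^2r_j^s\lesssim r_{j_0}^s. \tag{4.6}$$

**Step 5: conclusion.** For $a\in I_j$ we have
$$\mu_{j+1}-\rho_a\lambda_a=\sum_b(\rho_b-\rho_a)\chi_b\lambda_b+\rho_a\sum_b\chi_b(\lambda_b-\lambda_a)-\rho_a\Big(1-\sum_b\chi_b\Big)\lambda_a .$$
Apply the Cauchy–Schwarz inequality, Lemma 2.2(a) and (4.3) to the three terms respectively. This gives
$$\Big|\int g\,d(\mu_{j+1}-\rho_a\lambda_a)\Big|\lesssim e_ar_j^{s+1}\qquad\text{if }|g|\lesssim r_j\chi_a\text{ and }\operatorname{Lip}g\lesssim1. \tag{4.7}$$
Moreover,
$$\mu_{j+1}-\mu_j=\sum_{a\in I_j}\chi_a(\mu_{j+1}-\rho_a\lambda_a),$$
and each summand has total mass zero by (4.5). So the integral of a $1$-Lipschitz function $h$ against the $a$-th summand is $O(e_ar_j^{s+1})$, by (4.7) with $g=(h-h(z_a))\chi_a$.

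Now let $p\in E$, and choose $a\in I_j$ with $d(p,z_a)\le2r_j$. Let $h$ be $1$-Lipschitz and supported in $B(p,r_j)$. Then (4.7) also applies to $g=h$. Writing
$$\mu-\rho_a\lambda_a=(\mu_{j+1}-\rho_a\lambda_a)+\sum_{l>j}(\mu_{l+1}-\mu_l),$$
we obtain
$$\Big|\int h\,d(\mu-\rho_a\lambda_a)\Big|\lesssim\sum_{l\ge j}\ \sum_{b\in I_l,\ d(z_b,p)\le2r_j}e_br_l^{s+1}.$$
Since $P_a$ is $C\epsilon_a$-close to an optimal plane for $\epsilon_a$, we also have $\int_{B(p,r_j)}|\nu_a|^2d\mu\lesssim\epsilon_a^2r_j^{s+2}$. By the Cauchy–Schwarz inequality,
$$\alpha(p,r_j)^2\lesssim\sum_{l\ge j}\frac{r_l}{r_j}\,r_j^{-s}\sum_{b\in I_l,\ d(z_b,p)\le2r_j}e_b^2r_l^s .$$
Integrate over $p\in B(z,r_{j_0})$ and sum over $j\ge j_0$. By (4.6), the result is $\lesssim r_{j_0}^s$. ∎

## 5. Proof of Theorem 2

### 5.1. Cubes and the T(1) theorem

We use Christ's cubes [Ch]. From now on $r_j=c\kappa^j$ for suitable constants $c>0$ and $\kappa\in(0,1/100]$, and we consider only $r_j<D$. There are nested partitions $\mathcal D_j$ of $E$, up to null sets, and an exponent $\eta>0$, such that each $Q\in\mathcal D_j$ satisfies $\operatorname{diam}Q\le r_j$, $\mu(Q)\approx r_j^s$, and
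$$\mu\{p\in Q:\operatorname{dist}(p,E\setminus Q)\le tr_j\}\lesssim t^\eta\mu(Q)\qquad(t>0). \tag{5.1}$$
Choose $z_Q\in Q$ and put $B_Q=B(z_Q,20r_j)$. For $Q\in\mathcal D_j$, write $Q'\sim Q$ if $Q'\in\mathcal D_j\cup\mathcal D_{j+1}$ and $d(z_Q,z_{Q'})\le10r_j$.

Let $\sigma_Q=\rho_Q\lambda_{P_Q}$ realize $\alpha(B_Q):=\alpha(z_Q,20r_j)$. Let $W_Q$ be the direction of $P_Q$, let $\nu_Q=\nu_{P_Q}$, and put $\alpha_Q=\max_{Q'\sim Q}\alpha(B_{Q'})$. For $h$ supported in $B_Q$,
$$\Big|\int h\,d(\mu-\sigma_Q)\Big|\lesssim\alpha_Qr_j^{s+1}\operatorname{Lip}h,\qquad\int_{B_Q}|\nu_Q|^2d\mu\lesssim\alpha_Q^2r_j^{s+2}. \tag{5.2}$$
In particular $|\nu_Q|\lesssim r_j$ on $B_Q$. If $Q'\sim Q$, then
$$P_Q,P_{Q'}\text{ are }C\alpha_Q\text{-close at }(z_Q,r_j),\qquad|\rho_Q-\rho_{Q'}|\lesssim\alpha_Q. \tag{5.3}$$
The first assertion follows from Lemma 2.1. For the second, we may assume that $\alpha_Q$ is small. Take $h=(r_{j+1}-d(\cdot,z_{Q'}))_+$. Then (5.2) and $\rho_Q\le C_2$ give $\int h\,d\lambda_{P_Q}\gtrsim r_j^{s+1}$. On the other hand, (5.2) and Lemma 2.2(a) give $|\rho_Q-\rho_{Q'}|\int h\,d\lambda_{P_Q}\lesssim\alpha_Qr_j^{s+1}$.

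Choose $c_0>0$ so that $B(0,c_0)$ lies in an open coordinate cube whose closure lies in $B(0,1)$. Let $\zeta\in C_c^\infty(B(0,c_0))$ be even and equal to $1$ on $B(0,c_0/2)$. For an admissible kernel $K$ put
$$K_j=(\zeta\circ\delta_{1/r_j}-\zeta\circ\delta_{1/r_{j+1}})K .$$
Then $K_j$ is odd, is supported in $B(0,c_0r_j)$, and has size $r_j^{-s}$ at scale $r_j$. The functions $K_j(p^{-1})$ have the same three properties.

**Proposition 5.1.** *Let $(K_j)$ be any family with these three properties, with finitely many nonzero terms, and let $g_j=\mu*K_j$. Then for every $R\in\mathcal D_{j_0}$,*
$$\int_R\Big|\sum_{j\ge j_0}g_j\Big|\,d\mu\lesssim\mu(R).$$

This implies Theorem 2, as follows. Let $T$ be the operator with kernel $\sum_jK_j(q^{-1}p)$, summed over a finite set of indices. It satisfies the standard kernel estimates uniformly.

Let $B$ be a ball centred on $E$ with radius $r\lesssim D$, and choose $j_0$ with $r_{j_0}\approx r$. Then $B$ meets boundedly many cubes of $\mathcal D_{j_0}$. The oscillation of $\sum_{j<j_0}g_j$ on $B$ is $\lesssim\sum_{j<j_0}r/r_j\lesssim1$. So $\|T1\|_{BMO}\lesssim1$ by Proposition 5.1, and likewise $\|T^*1\|_{BMO}\lesssim1$.

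Next suppose that $f$ is supported in $B$, that $|f|\le1$, and that $f$ is $\gamma$-Hölder with constant $r^{-\gamma}$. Then
$$\Big|Tf-f\sum_{j\ge j_0}g_j\Big|\lesssim\sum_{j\ge j_0}(r_j/r)^\gamma+\sum_{j<j_0}(r/r_j)^s\lesssim1 .$$
Thus $\int_B|Tf|\,d\mu\lesssim\mu(B)$, which gives the weak boundedness property.

The $T(1)$ theorem on spaces of homogeneous type ([DJS]; see [DH, Theorem 1.18]) states that standard kernel estimates, weak boundedness and $T1,T^*1\in BMO$ imply $L^2$ boundedness, quantitatively. So $\|T\|\lesssim1$, independently of the finite set of indices. Finally, $T_{K,\epsilon}f$ differs from a pointwise limit of such $Tf$ by at most a constant times the Hardy–Littlewood maximal function of $f$. Hence $K$ is bounded.

### 5.2. Set-up for Proposition 5.1

Fix $f$ supported in $R$ with $|f|\le1$. Let $\langle f\rangle_Q$ be its mean on $Q$. For cubes of generations $j\ge j_0$ put
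$$F_j=\sum_{Q\in\mathcal D_j}\langle f\rangle_Q\mathbf 1_Q,\qquad\Delta_j=F_j-F_{j-1},\qquad\Omega_Q=\max_{Q'\sim Q}|\langle f\rangle_Q-\langle f\rangle_{Q'}|,$$
where $F_{j_0-1}=0$. Only cubes with $d(z_Q,z_R)\le20r_{j_0}$ contribute to the estimates below. Summing over those cubes, put
$$e_j^2=\sum_{Q\in\mathcal D_j}(\alpha_Q+\Omega_Q)^2\mu(Q).$$
We claim that
$$\sum_{j\ge j_0}e_j^2\lesssim\mu(R). \tag{5.4}$$

For the $\alpha_Q$ this follows from Proposition 4.1. For the $\Omega_Q$, let $Q,Q'\in\mathcal D_j$ be at distance $\lesssim r_j$. Then
$$\langle f\rangle_Q-\langle f\rangle_{Q'}=\sum_{i=j_0}^j(\Delta_i|_Q-\Delta_i|_{Q'}).$$
The $i$-th term vanishes unless $Q$ and $Q'$ lie in different cubes of $\mathcal D_i$. In that case both lie within $Cr_j$ of the complements of those cubes. A neighbour in $\mathcal D_{j+1}$ is first compared with its parent. So (5.1) and Minkowski's inequality give
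$$\Big(\sum_{Q\in\mathcal D_j}\Omega_Q^2\mu(Q)\Big)^{1/2}\lesssim\sum_{i=j_0}^{j+1}\kappa^{\eta(j-i)/2}\|\Delta_i\|_{L^2(\mu)} .$$
Since $\sum_i\|\Delta_i\|^2_{L^2(\mu)}\le\mu(R)$, this proves (5.4).

We will show that for each $j\ge j_0$,
$$\Big|\int fg_j\,d\mu\Big|\lesssim\kappa^{j-j_0}\mu(R)+\sum_{l\ge j_0}\kappa^{|j-l|/2}e_l^2. \tag{5.5}$$
Summing over $j$ and using (5.4) then proves Proposition 5.1 by duality. Fix $j$ from now on. We need two tools.

**Gluing.** Choose nonnegative functions $\chi_Q$, $Q\in\mathcal D_l$, of size $1$ at scale $r_l$ and supported in $B(z_Q,4r_l)$, whose sum is $1$ on $U_l=\{\operatorname{dist}(\cdot,E)<2r_l\}$. Given smooth functions $\ell_Q$, put $[\ell]_l=\sum_{Q\in\mathcal D_l}\chi_Q\ell_Q$.

Suppose that $\ell_{Q'}-\ell_Q$ has size $t_Q$ at scale $r_l$ on $B_Q$ whenever $Q'\sim Q\in\mathcal D_l$. The product rule gives:

- **(G1)** $[\ell]_l-\ell_Q$ has size $t_Q$ at scale $r_l$ on $B(z_Q,2r_l)$.
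- **(G2)** On $U_{l+1}$ we have $[\ell]_{l+1}-[\ell]_l=\sum_{Q\in\mathcal D_l}h_Q$, where
$$h_Q=\chi_Q\sum_{Q'\in\mathcal D_{l+1}}\chi_{Q'}(\ell_{Q'}-\ell_Q)$$
has size $t_Q$ at scale $r_l$ and is supported in $B(z_Q,4r_l)$.

Let $f_l$ be the function obtained by gluing the constants $\langle f\rangle_Q$. For it we may take $t_Q=\Omega_Q$. Note also that $|f_l-\langle f\rangle_Q|\le\Omega_Q$ and $|f_{l+1}-\langle f\rangle_Q|\le\Omega_Q$ on $E\cap B(z_Q,4r_l)$.

**Convolution with a flat measure.** Let $\psi$ be supported in $B(0,r_j)$ and of size $r_j^{-s}$ at scale $r_j$. For $x\in V_1$ and a $k$-dimensional subspace $W\subset V_1$ put
$$\psi^\flat(x)=\int_{\pi^{-1}(x)}\psi,\qquad\Psi_W(x)=\int_W\psi^\flat(x+w)\,dw .$$
Then $|\nabla^m\Psi_W|\lesssim_m r_j^{-m}$, and $r_j^m\nabla^m\Psi_W(0)$ is a Lipschitz function of $W$, with constant $\lesssim_m1$. The map $q\mapsto q^{-1}p$ carries $\lambda_{P_Q}$ to surface measure on $\pi^{-1}(\nu_Q(p)+W_Q)$. Hence, for $Q\in\mathcal D_j$,
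$$\mu*\psi=\rho_Q\Psi_{W_Q}(\nu_Q)+u_Q,\qquad u_Q=(\mu-\sigma_Q)*\psi. \tag{5.6}$$
By (5.2), $u_Q$ has size $\alpha_Q$ at scale $r_j$ on $B(z_Q,10r_j)$.

### 5.3. Smoothing the test function

Since $K_j$ is odd, $K_j^\flat$ is an odd function on $V_1$. So for $\psi=K_j$ we have $\Psi_W(0)=0$. By (5.6), $|g_j|\lesssim\alpha_Q+|\nu_Q|/r_j$ on $Q\in\mathcal D_j$. Therefore
$$\Big|\int(F_j-f_j)g_j\,d\mu\Big|\lesssim\sum_{Q\in\mathcal D_j}\Omega_Q\alpha_Q\mu(Q)\le e_j^2 .$$

Next let $S\in\mathcal D_i$ with $i\ge j$ and $S\subset Q\in\mathcal D_j$. Let $A_S$ be the sum of $\alpha_{S'}$ over the cubes $S'\supset S$ of generations $j,\dots,i$. By (5.3), the function $\nu_Q-\nu_S$, which is affine in $\pi q$, has slope $\lesssim A_S$. So (5.6) gives
$$|g_j(p)-g_j(p')|\lesssim r_j^{-1}\big(|\nu_S(p)|+|\nu_S(p')|+r_iA_S\big)\qquad(p,p'\in S).$$
By (5.2), it follows that $\int_S|g_j-\langle g_j\rangle_S|\,d\mu\lesssim\kappa^{i-j}A_S\mu(S)$.

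On $S$, the function $\Delta_{i+1}$ has mean zero and is bounded by $\Omega_S$. Since $f-F_j=\sum_{i\ge j}\Delta_{i+1}$, the Cauchy–Schwarz inequality gives
$$\Big|\int(f-F_j)g_j\,d\mu\Big|\lesssim\sum_{i\ge j}\kappa^{i-j}e_i\sum_{l=j}^ie_l\lesssim\sum_{l\ge j}\kappa^{(l-j)/2}e_l^2 .$$

It remains to prove (5.5) with $f_j$ in place of $f$. Write $K_j=K^-+K^+$, where
$$K^\pm(p)=\tfrac12\big(K_j(p)\pm K_j(p^{-1})\big).$$
Since $K_j^\flat$ is odd, $(K^+)^\flat=0$. We treat each part by telescoping over the generations $j_0\le l\le j$.

### 5.4. The antisymmetric part

Put $\varphi=K^-$. Since $\varphi(p^{-1})=-\varphi(p)$,
$$2\int f_j\,(\mu*\varphi)\,d\mu=\iint\big(f_j(q)-f_j(p)\big)\varphi(p^{-1}q)\,d\mu(q)\,d\mu(p). \tag{5.7}$$
For $Q\in\mathcal D_l$ with $l\le j$, define
$$\mathcal L_Qh(p)=\rho_Q\int\big(h(pu)-h(p)\big)\varphi(u)\,d\lambda_{\pi^{-1}(W_Q)}(u).$$
This operator annihilates constants.

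Suppose that $h$ has size $t$ at scale $r_l$ on $B(p,r_j)$. Then the integrand, as a function of $u$, has size $\kappa^{j-l}tr_j^{-s}$ at scale $r_j$. So Lemma 2.2(a) and (5.3) give
$$|\mathcal L_Qh(p)|\lesssim\kappa^{j-l}t,\qquad|(\mathcal L_{Q'}-\mathcal L_Q)h(p)|\lesssim\kappa^{j-l}t\,\alpha_Q\quad(Q'\sim Q). \tag{5.8}$$

Suppose instead that $h$ has size $t$ at scale $r_l$ everywhere and is supported in $B(z_Q,4r_l)$. For $\|u\|\le r_j$, the function $p\mapsto h(pu)-h(p)$ has size $\kappa^{j-l}t$ at scale $r_l$. To see this, normalize $z_Q=0$ and $r_l=1$, and apply the mean value theorem in $u$ to the $p$-derivatives of $h(pu)$. Thus $\mathcal L_Qh$ also has size $\kappa^{j-l}t$ at scale $r_l$, and it is supported in $B_Q$. By (2.1), $\int\mathcal L_Qh\,d\sigma_Q=0$. So (5.2) gives
$$\Big|\int\mathcal L_Qh\,d\mu\Big|\lesssim\kappa^{j-l}t\,\alpha_Q\mu(Q). \tag{5.9}$$

Put
$$\Lambda_l=\sum_{Q\in\mathcal D_l}\int_Q\mathcal L_Qf_l\,d\mu .$$
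By (5.8), $|\Lambda_{j_0}|\lesssim\kappa^{j-j_0}\mu(R)$. For $j_0\le l<j$, write $f_{l+1}-f_l=\sum_Qh_Q$ on $U_{l+1}$ as in (G2). Then
$$\Lambda_{l+1}-\Lambda_l=\sum_{Q\in\mathcal D_l}\Bigg[\sum_{\substack{Q'\in\mathcal D_{l+1}\\Q'\subset Q}}\int_{Q'}(\mathcal L_{Q'}-\mathcal L_Q)f_{l+1}\,d\mu+\sum_{Q''\in\mathcal D_l}\int_{Q''}(\mathcal L_{Q''}-\mathcal L_Q)h_Q\,d\mu+\int\mathcal L_Qh_Q\,d\mu\Bigg].$$
Only $Q''\sim Q$ contribute to the middle sum. By (G1), (G2), (5.8) and (5.9),
$$|\Lambda_{l+1}-\Lambda_l|\lesssim\kappa^{j-l}(e_l^2+e_{l+1}^2).$$

Finally, let $p\in Q\in\mathcal D_j$. The integrand in (5.7), as a function of $q$, has size $\Omega_Qr_j^{-s}$ at scale $r_j$. Replacing $d\mu(q)$ by $d\sigma_Q(q)$ changes the inner integral by $O(\Omega_Q\alpha_Q)$. Replacing $P_Q$ by the parallel plane through $p$ changes it by $O(\Omega_Q|\nu_Q(p)|/r_j)$, by Lemma 2.2(a). The resulting integral is $\mathcal L_Qf_j(p)$.

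Hence (5.7) equals $\Lambda_j+O(e_j^2)$. Summing the telescoping series shows that it is bounded by the right side of (5.5).

### 5.5. The symmetric part

We first write
$$K^+=\sum_{i>n}r_j^{w_i}X_i\psi_i, \tag{5.10}$$
where each $\psi_i$ is supported in $B(0,r_j)$ and has size $r_j^{-s}$ at scale $r_j$.

To do so, normalize $r_j=1$. The function $K^+$ is supported in a coordinate cube, and its integral in the variables $x_i$, $i>n$, vanishes. Integrate in these variables one at a time, each time subtracting the marginal multiplied by a fixed bump function. This gives $K^+=\sum_{i>n}\partial_i\psi_i'$, with $\psi'_i$ of size $1$ and supported in the same cube.

For $i>n$ we have $\partial_i=\sum_{m>n}c_{im}X_m$ with polynomial coefficients, because the two frames are related by a unipotent polynomial matrix. The fields $\partial_i$ and $X_m$ are divergence free. Taking formal transposes therefore gives $\partial_i\psi'_i=\sum_{m>n}X_m(c_{im}\psi'_i)$. This proves (5.10).

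Fix one term $r_j^wY\psi$ of (5.10). Thus $Y=X_i$ for some $i>n$, and $w=w_i\ge2$. We must estimate $r_j^w\int f_j\,Y(\mu*\psi)\,d\mu$.

Let $Q\in\mathcal D_l$, and let $h$ be supported in $B(z_Q,4r_l)$ and of size $t$ at scale $r_l$. By (2.1),
$$\int f_l\,Yh\,d\mu=\int(f_l-\langle f\rangle_Q)Yh\,d\mu+\langle f\rangle_Q\int Yh\,d(\mu-\sigma_Q).$$
Hence
$$r_j^w\Big|\int f_l\,Yh\,d\mu\Big|\lesssim\kappa^{w(j-l)}\,t\,(\Omega_Q+\alpha_Q)\mu(Q). \tag{5.11}$$

Let $\Psi_W$ be associated with our fixed function $\psi$. For every cube $Q$ put
$$\ell_Q=\rho_Q\big(\Psi_{W_Q}(0)+\nabla\Psi_{W_Q}(0)\cdot\nu_Q\big).$$
This is an affine function of $\pi q$, so $Y\ell_Q=0$. By (5.3), for $Q\in\mathcal D_l$ with $l\le j$, the gluing hypothesis holds with
$$t_Q=\frac{r_l}{r_j}\,\alpha_Q=\kappa^{-(j-l)}\alpha_Q .$$
Because $w\ge2$, the gain in (5.11) outweighs this loss.

Put $H_l=[\ell]_l$ and
$$\Lambda'_l=r_j^w\int f_l\,YH_l\,d\mu .$$
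By (G1) and $Y\ell_Q=0$, we have $r_j^w|YH_l|\lesssim\kappa^{j-l}\alpha_Q$ on $Q\in\mathcal D_l$. In particular $|\Lambda'_{j_0}|\lesssim\kappa^{j-j_0}\mu(R)$.

For $j_0\le l<j$, write $H_{l+1}-H_l=\sum_Qh_Q$ on $U_{l+1}$ as in (G2). Then
$$\Lambda'_{l+1}-\Lambda'_l=r_j^w\int(f_{l+1}-f_l)\,YH_{l+1}\,d\mu+r_j^w\sum_{Q\in\mathcal D_l}\int f_l\,Yh_Q\,d\mu .$$
For the first term, use the pointwise bound on $YH_{l+1}$ and the bound $|f_{l+1}-f_l|\le2\Omega_Q$ on $Q$. For the second, use (5.11). We get
$$|\Lambda'_{l+1}-\Lambda'_l|\lesssim\kappa^{j-l}(e_l^2+e_{l+1}^2).$$

Finally, by (5.6), on $U_j$ we have
$$\mu*\psi-H_j=\sum_{Q\in\mathcal D_j}\chi_Qu_Q+\sum_{Q\in\mathcal D_j}\chi_Qv_Q,\qquad v_Q=\rho_Q\Psi_{W_Q}(\nu_Q)-\ell_Q .$$
By (5.11) with $l=j$ and $t=\alpha_Q$, the first sum contributes $O(e_j^2)$. Taylor's formula gives $|v_Q|\lesssim|\nu_Q|^2/r_j^2$, and $Yv_Q=0$. So $r_j^w|Y(\chi_Qv_Q)|\lesssim|\nu_Q|^2/r_j^2$, and by (5.2) the second sum also contributes $O(e_j^2)$.

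Thus $r_j^w\int f_j\,Y(\mu*\psi)\,d\mu=\Lambda'_j+O(e_j^2)$, which is bounded by the right side of (5.5). This proves (5.5), Proposition 5.1 and Theorem 2. ∎

## 6. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Suppose that all admissible kernels are bounded and that some $\mathcal X_\varepsilon$ is Carleson. Then $\beta^2$ is Carleson, by Theorem 1 and the bound $\beta\lesssim1$.

Conversely, suppose that $\mu$ is uniformly rectifiable. Theorem 2 gives boundedness. To see that $\mathcal X_\varepsilon$ is Carleson for small $\varepsilon$, it suffices to show that $\beta\gtrsim1$ on it.

Let $(p,r)\in\mathcal X_\varepsilon$, with exotic measure $\omega$ and subspace $S$. Let $P$ be a vertical $k$-plane with direction $W$. Since $\dim S>k$, there is a unit vector $v\in S\cap W^\perp$. The points $\pm v/2$ lie in $\operatorname{supp}\omega$, and one of them, say $y$, satisfies $|\nu_P(y)|\ge1/2$. For small $\varepsilon$, testing with $(1/4-d(\cdot,y))_+$ gives $\mu_{p,r}(B(y,1/4))\gtrsim1$. This ball lies in $B(0,1)$, and $|\nu_P|\ge1/4$ on it. Since $P$ was arbitrary, $\beta(p,r)\gtrsim1$.

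For the second part, let $\omega$ be exotic. The Lie algebra of its stabilizer contains $S$, and hence the graded subalgebra $\mathfrak s$ generated by $S$. So $\mathfrak s\subset\operatorname{supp}\omega$. Comparing Hausdorff dimensions gives
$$\dim_h\mathfrak s\le s. \tag{6.1}$$
Under the stated hypothesis there are therefore no exotic measures, and $\mathcal X_\varepsilon$ is empty.

In a Carnot group with $k=n-1$, the space $V_1$ generates $\mathfrak g$, and $\dim_h\mathfrak g=s+1$. In $\mathbb H^N$ with $k\ge N$, a $(k+1)$-dimensional subspace of $V_1$ is not isotropic. It therefore generates a subalgebra of homogeneous dimension $k+3=s+1$. ∎

*Comparison with HSDC.* In $\mathbb G_\eta$, (6.1) forces $S$ to be isotropic, of dimension $m\in\{k+1,k+2\}$. Invariance under $S$ then gives $\omega=\mathcal H^m|_S\times\gamma$ for some measure $\gamma$ on $\mathbb R$. So $\omega$ is one of the comparison measures of [HJ], and $\mathcal X_\varepsilon$ is contained in the set that their $\varepsilon$-HSDC requires to be Carleson. Thus Theorem 1 implies their theorem. They also prove that HSDC is necessary for uniform rectifiability, so in $\mathbb G_\eta$ Theorem 3 holds equally with their condition in place of ours.

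*Proof of Corollary 4.* Here $k=2N-1$ and $s=2N+1$, and $\mu$ is $s$-regular (see [CLY1, CLY2]). With the Korányi norm, the components of the Riesz kernel are multiples of $X_i\|p\|^{-2N}$, $1\le i\le2N$. They are smooth away from $0$ and homogeneous of degree $-s$. They are odd, because the norm is even and $\delta_{-1}$ is an automorphism reversing each $X_i$, $i\le 2N$. So they are admissible.

For $N\ge2$, the main theorem of [CLY1] states that the squared $L^2$ $\beta$-numbers of an intrinsic Lipschitz graph, taken with respect to vertical hyperplanes, are Carleson. Theorem 2 then gives (1). Part (2) follows from Theorem 3 and Lemma 2.3. ∎
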